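\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{qu}{Question}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\HH}{\mathbb H}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}}

\title{Large embedded balls and rank in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a closed orientable 3-manifold with sectional curvature at most $-1$ has fundamental group generated by $k$ elements and contains an embedded ball of radius $r$, then $k\ge\frac12(\cosh r+1)$. This was known with the Heegaard genus in place of $k$. For a ball in the convex core of any complete orientable hyperbolic 3-manifold we also obtain $k\ge\frac{\pi}{6}\cosh r$, which answers a question of McMullen. The second bound is sharp up to an additive constant, even for Heegaard genus.
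\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, orientable 3-manifold whose sectional curvatures are at most $-1$. A large embedded ball in $M$ ought to force complicated topology. Two natural measures of complexity are the Heegaard genus $g$ and the \emph{rank}, the least number of generators of $\pi_1M$. The rank is at most $g$, and Li \cite{Li} showed that it can be smaller by any amount, even for hyperbolic manifolds.

Bachman, Cooper and White \cite{BCW} proved that an embedded ball of radius $r$ forces $g\ge\frac12\cosh r$. They improved this to $g\ge\frac12(\cosh r+1)$ using a min-max theorem announced by Pitts and Rubinstein; the necessary genus bounds have since been proved \cite{DP,Ket}. They asked whether, for hyperbolic $M$, the radius is bounded by any function of the rank. McMullen had asked this in 1989 for balls in the convex core of a complete hyperbolic 3-manifold (see \cite[Question 1]{BS}).

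White \cite{Wh} bounded the minimum of the injectivity radius in terms of rank, but these questions concern its maximum. Bowditch \cite{Bow} bounded $r$ in terms of the homeomorphism type. Biringer and Souto \cite{BS} bounded it in terms of the rank together with a lower bound on the injectivity radius. We answer both questions with no extra hypothesis.

\begin{thm}\label{main}
Suppose that $M$ is a closed, connected, orientable Riemannian 3-manifold with sectional curvatures at most $-1$, and that $\pi_1M$ is generated by $k$ elements. If $M$ contains an embedded ball of radius $r$, then
\[k\ge\frac{\cosh r+1}{2}.\]
\end{thm}

In constant curvature the coefficient $\frac12$ can be increased, and we determine its best value.

\begin{thm}\label{hyp}
Suppose that $M$ is a complete, connected, orientable hyperbolic 3-manifold and that $\pi_1M$ is generated by $k$ elements. If the convex core of $M$ contains an embedded ball of radius $r>0$, then
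\[k\ge\max\left\{\frac{\cosh r+1}{2},\ \frac{\pi}{6}\cosh r\right\}.\]
\end{thm}

\begin{thm}\label{sharp}
For every sufficiently large $r$ there is a closed orientable hyperbolic 3-manifold which contains an embedded ball of radius $r$ and has Heegaard genus less than $\frac{\pi}{6}\cosh r+7$.
\end{thm}

The lower bounds come from an isoperimetric statement. We write $\Per(E)$ for the perimeter of a set $E$, which is the area of $\partial E$ when $E$ is smooth. A closed manifold is its own convex core.

\begin{thm}\label{profile}
Suppose that $M$ is as in Theorem \ref{main}, or is a convex cocompact orientable hyperbolic 3-manifold, and that $\pi_1M$ is generated by $k$ elements. Let $\mu$ be a probability measure which is absolutely continuous with respect to volume and has compact support in the interior of the convex core. Then for each $v\in(0,1)$ there is a bounded set $E\subset M$ with
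\[\mu(E)=v\qquad\text{and}\qquad \Per(E)\le4\pi(k-1).\]
\end{thm}

In particular the Cheeger constant of a closed $M$ is at most $8\pi(k-1)/\vol(M)$. So rank grows linearly with degree in any family of covers with property $(\tau)$, such as the congruence covers of a closed arithmetic hyperbolic 3-manifold. Lackenby \cite{La} proved this for Heegaard genus. By \cite{AN} and virtual fibering \cite{Ag2}, it follows that these arithmetic groups do not have fixed price. A different group without fixed price was recently constructed in \cite{OAI}.

To prove Theorem \ref{profile} we sweep out $M$ by geodesic chords, starting from a wedge of $k$ loops, and keep the chords drawn so far inside a set of small perimeter. Each new batch of chords increases the perimeter slightly. To restore it we enlarge the set to a mean convex one, pass to the cover determined by the loops, and pull tight a surface of genus at most $k$ around the chords. This step is modelled on the shrinkwrapping of Calegari--Gabai \cite{CG} and Soma \cite{So}. Projecting back to $M$ loses control of the genus but not of the area, and only the area is needed to continue. The passage from area to radius in Theorem \ref{main} is that of \cite{BCW}. The extra factor $\pi/3$ in Theorem \ref{hyp} is the reciprocal of B\"or\"oczky's density bound for planar horoball packings \cite{Bor}; compare Bavard's theorem for surfaces \cite{Bav}.

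In variable curvature our results only place the best coefficient between $\frac12$ and $\frac\pi6$.

\begin{qu}
Does $k\ge\frac\pi6\cosh r$ hold under the hypotheses of Theorem \ref{main}?
\end{qu}

\section{Sweepouts}

In this section $M$, $k$ and $\mu$ are as in Theorem \ref{profile}. A \emph{domain} is a compact 3-dimensional submanifold with smooth boundary. The principal curvatures $\kappa_1\le\kappa_2$ of its boundary are signed so that they are positive for a small ball. For sets of finite perimeter we refer to \cite{Mag}.

\subsection{Chords}

Let $\gamma_1,\dots,\gamma_k$ generate $\Gamma=\pi_1M$; we may assume none is trivial. The group $\Gamma$ fixes no point at infinity of $\tilde M$, so the smooth function $\sum d(x,\gamma_ix)^2$ is proper on $\tilde M$. Let $\tilde x_0$ be a minimum and $x_0$ its image in $M$. Let $X$ be the wedge of geodesic loops at $x_0$ representing the $\gamma_i$. It leaves $x_0$ in $2k$ unit directions $v_i$.

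Since the gradient vanishes at $\tilde x_0$, some combination of all the $v_i$ with positive coefficients is zero. Also the $v_i$ span at least a plane, since otherwise $\Gamma$ would preserve a geodesic. We call a wedge of geodesic loops with these two properties \emph{balanced}.

A \emph{web} in a Riemannian 3-manifold is the last of four compact sets $F_0\subset F_1\subset F_2\subset F_3$, where $F_0$ is the image of a balanced wedge, and each point of $F_j\setminus F_{j-1}$ lies on a geodesic segment in $F_j$ with both endpoints in $F_{j-1}$.

There is a finite set $\Lambda\subset\Gamma\tilde x_0$ such that the coned 3-simplices with vertices in $\Lambda$ project to cover the support of $\mu$. If $M$ is closed, this follows by straightening a fundamental cycle. In the convex cocompact case it holds because a compact subset of the interior of the convex hull of the limit set lies in the convex hull of finitely many orbit points.

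Let $I=[0,1]$, and let $c:I\to\tilde M$ be the lift, starting at $\tilde x_0$, of an edge path in $X$, chosen to visit every point of $\Lambda$. For $u=(t_0,t_1,t_2,t_3,s_1,s_2)\in I^6$ define three \emph{chords}
\[\sigma_j(u)=[y_{j-1},c(t_j)],\qquad j=1,2,3.\]
Here $y_0=c(t_0)$, and $y_j$ is the point a fraction $s_j$ of the way along $\sigma_j(u)$. For compact $P\subset I^6$, let $F(P)\subset M$ be the union of $X$ with the images of the chords $\sigma_j(u)$, $u\in P$. Then $F(\{0\})=X$, and $F(I^6)$ contains the support of $\mu$.

\subsection{Saddle neighborhoods}

Fix $\epsilon\in(0,1)$. A cooriented surface is \emph{$\epsilon$-saddle} at a point if $\kappa_1<0$ or $\kappa_2<\epsilon$ there. This is an open condition on the second fundamental form, and it survives subtracting a positive semidefinite form.

A compact set $G$ is \emph{supported} if near each frontier point $x$ there is a smooth function $w$ such that $w(x)=0$, $dw(x)\ne0$, $\{w\le0\}\subset G$, and the boundary of $\{w\le 0\}$ is $\epsilon$-saddle at $x$.

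\begin{lem}\label{smooth}
Every neighborhood $V$ of a supported set $G$ contains a domain $O$ with $G\subset\inte O$ and $\epsilon$-saddle boundary.
\end{lem}

\begin{proof}
At a frontier point $x$, add a small multiple of $d(x,\cdot)^2$ to $w$, restrict to a small closed ball $B\subset V$ about $x$, and subtract a small positive constant. Now $w(x)<0$, all level sets of $w$ are regular and $\epsilon$-saddle, and $\{w\le0\}\cap\partial B\subset\inte G$.

Choose finitely many such pairs $(B_i,w_i)$ so that the interiors of the sets $G_i=\{w_i\le0\}\subset B_i$ cover the frontier of $G$. By Sard's theorem we can adjust the constants so that at each point of $\bigcup G_i\setminus\inte G$ the differentials of those $w_i$ which vanish are independent. Let $\beta_i\ge0$ be smooth, supported in $\inte B_i$, and equal to $1$ near $G_i\setminus\inte G$. Put
\[\Phi=\sum\beta_ie^{-\lambda w_i},\qquad O=G\cup\{\Phi\ge1\}.\]
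Then $O\subset V$, and $O$ contains the neighborhood $G\cup\bigcup G_i$ of $G$. Near its frontier $O$ is given by $f\le0$, where $f=-\lambda^{-1}\log\Phi$.

Consider frontier points $x_\lambda\to x$ along a sequence $\lambda\to\infty$. The terms of $\Phi$ with $x\notin G_i$ are exponentially small in $C^2$ near $x$. For the other terms $w_i(x)=0$ and $\beta_i=1$ near $x$. We may assume that their weights $\theta_i=e^{-\lambda w_i(x_\lambda)}$ converge, and the limits sum to $1$. At $x_\lambda$ we have $df=\sum\theta_i\,dw_i+o(1)$, which stays away from zero, and on $\ker df$ we have
\[\nabla^2f=\sum\theta_i\nabla^2w_i-\lambda\sum\theta_i\,dw_i^2+o(1).\]
If two limiting weights are positive, then $\kappa_1\to-\infty$ by independence. If only the $i$th is positive, the second fundamental form is at most that of a level set of $w_i$, up to $o(1)$. So for large $\lambda$ the frontier of $O$ is everywhere smooth and $\epsilon$-saddle.
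\end{proof}

\begin{lem}\label{saddle}
Every neighborhood $V$ of a web $F$ contains a domain $O$ with $F\subset\inte O$ and $\epsilon$-saddle boundary.
\end{lem}

\begin{proof}
By Lemma \ref{smooth} it suffices to find a supported set in $V$ which contains $F$. Take Fermi coordinates $(s,w)$ along a geodesic segment of length $\ell$. The \emph{tube} of end radius $\delta$ is the image of
\[|w|\le\rho(s)=\delta\,\frac{\cosh a(s-\ell/2)}{\cosh(a\ell/2)},\qquad 0\le s\le\ell.\]
The Christoffel symbols are $O(|w|)$. So for a unit vector $e$ the curve $(s,\rho(s)e)$ in the side of the tube has acceleration $a^2\rho\,e+O(\rho)$. For small $\delta$ the implied constant depends only on the curvature near $F$, and the outward normal is close to $e$. Fix $a$ large. Then for small $\delta$ this curve bends away from the tube, so $\kappa_1<0$ on the side. Thus a finite union of thin tubes is supported, provided their end discs lie in its interior.

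\claim{1} There is a supported set $G_0\subset V$ with $F_0\subset\inte G_0$.

\smallskip
Take the tubes of end radius $\delta$ about the loops. Their radii are at least $b\delta$, where $b>0$ is independent of $\delta$. Their end discs lie in the closed ball $B$ of radius $\delta$ about the vertex. Use normal coordinates at the vertex.

Suppose the $v_i$ span three dimensions. Then every direction makes an angle with some $v_i$ which is uniformly less than $\pi/2$. So for small $\delta$ the ball $B$ lies in the interior of the union of the tubes, and we are done.

Otherwise the convex hull of the $v_i$ is a plane polygon $Q$ with $0$ in its interior. Write the coordinates as $(y,z)$, with $y$ in this plane, and put $\lambda=\delta^{2/5}$. The geodesics joining adjacent vertices of $\lambda Q$ are within $O(\lambda^3)=o(\delta)$ of its sides. Add tubes of end radius $b\delta/2$ about them. Their end discs lie in the interiors of the first tubes. Finally add the plate
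\[\{(y,z):y\in\lambda Q,\ |z|\le\delta\,\psi(y/\lambda)\},\]
where $\psi$ is smooth and positive, equal to $2$ near $0$ and to $b/8$ on $\partial Q$. For small $\delta$ the plate contains $B$ in its interior, and its rim lies in the interior of the union of the tubes. Its two faces have second fundamental form $O(\lambda+\delta/\lambda^2)=o(1)$, so they are $\epsilon$-saddle. This proves Claim 1.

\medskip
Now suppose $G_{j-1}\subset V$ is supported and $F_{j-1}\subset\inte G_{j-1}$. Each point of $F_j\setminus\inte G_{j-1}$ is interior to a geodesic segment in $F_j$ with endpoints in $\inte G_{j-1}$. A thin tube about that segment lies in $V$ and has its end discs in $\inte G_{j-1}$. By compactness, adding finitely many such tubes gives a supported set $G_j$ with $F_j\subset\inte G_j$. The set $G_3$ is the one required.
\end{proof}

\subsection{Enclosing surfaces}

We use the following theorem of Alexander, Berg and Bishop \cite{ABB}. A Riemannian manifold with boundary is locally CAT$(\kappa)$ in its path metric if its sectional curvatures are at most $\kappa$, and the intrinsic curvature of the boundary is at most $\kappa$ on each tangent plane whose normal curvature vectors all point out of the manifold.

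\begin{pro}\label{enclose}
Suppose that $P\subset I^6$ is compact, connected and contains $0$. Let $W\ne M$ be a connected domain with $F(P)\subset\inte W$ and $\kappa_1+\kappa_2\ge0$ on $\partial W$. Then for every $\eta>0$ there is a set $U\subset W$ which contains a neighborhood of $F(P)$ and has
\[\Per(U)\le4\pi(k-1)+\eta.\]
\end{pro}

\begin{proof}
Where all normal curvature vectors of $\partial W$ point outward we have $\kappa_2\le0$, and so $\kappa_1=\kappa_2=0$. Hence $W$ is locally CAT$(-1)$. It is therefore aspherical, with word hyperbolic fundamental group. Let $\hat W$ be the cover of $W$ corresponding to the image of $\pi_1X$ in $\pi_1W$.

\claim{1} The set $F(P)$ is the image of a web $\hat F\subset\inte\hat W$.

\smallskip
Lift $X$ to $\hat W$, and with it the edge path defining $c$. For $j=1,2,3$ in turn, lift the image of $\sigma_j(u)$ so that it ends at the point corresponding to $c(t_j)$. Its initial point and the lift of $y_{j-1}$ have the same image in $W$, vary continuously with $u$, and agree when $u=0$. So they agree for all $u\in P$. This proves Claim 1.

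\medskip
By Lemma \ref{saddle}, $\hat F$ lies in the interior of a domain $O\subset\inte\hat W$ with $\epsilon$-saddle boundary.

\claim{2} There is a domain $K\subset\inte\hat W$ with $O\subset\inte K$, such that $\partial K$ has no sphere components and $|\chi(\partial K)|\le2(k-1)$.

\smallskip
The manifold $W$ is irreducible, has nonempty boundary, and has no $\mathbb Z^2$ in its fundamental group. So $\inte W$ admits a complete hyperbolic metric, by Thurston's hyperbolization theorem \cite{Kap}. Its cover $\inte\hat W$ has finitely generated fundamental group. By the tameness theorem \cite{Ag1,CG} it is the interior of a compact manifold. Hence $O$ lies in the interior of a domain $K$ whose inclusion in $\hat W$ is a homotopy equivalence.

Now $K$ is aspherical and not simply connected, so $\partial K$ contains no spheres. Since $\pi_1K$ is generated by $k$ elements,
\[\chi(\partial K)=2\chi(K)=2(1-b_1(K)+b_2(K))\ge2(1-k).\]
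This proves Claim 2.

\medskip
Let $Z=\hat W\setminus\inte O$. Where all normal curvature vectors of $\partial O$ point out of $Z$ we have $0\le\kappa_1\le\kappa_2<\epsilon$. By the Gauss equation and \cite{ABB}, each component of $Z$ is a complete locally CAT$(-1+\epsilon^2)$ space. Its universal cover is then CAT$(-1+\epsilon^2)$ \cite[II.4.1]{BH}.

Let $S\to\partial K$ be a cover which is connected of degree $d$ over each of the $b$ components of $\partial K$. One-vertex triangulations of the components of $S$ have $2d|\chi(\partial K)|+2b$ triangles in all. Homotop each edge to a geodesic of $Z$. By Reshetnyak's majorization theorem \cite{Re}, each resulting triangle bounds a 1-Lipschitz image of its comparison triangle, and this has area at most $\pi/(1-\epsilon^2)$. We obtain a Lipschitz map $\phi:S\to Z$. Since the components of $Z$ are aspherical, $\phi$ is homotopic in $Z$ to the covering map, by a homotopy $H$ which we may take to be Lipschitz. For small $\epsilon$ and large $d$,
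\[\frac1d\area(\phi)\le\frac{\pi}{1-\epsilon^2}\Big(4(k-1)+\frac{2b}{d}\Big)\le4\pi(k-1)+\eta.\]

The real 3-chain $K+\frac1dH$, with $H$ suitably oriented, has boundary $\frac1d\phi$. Let $m$ be its multiplicity function. It has compact support in $\hat W$, and $m=1$ almost everywhere on $O$ because $H$ avoids $\inte O$. Extend $m$ by zero over an outer collar of $\hat W$. Its total variation is then at most $\frac1d\area(\phi)$.

Define a function $n$ on $M$ by summing $|m|$ over the fibers of $\hat W\to W$, with $n=0$ off $W$. The total variation of $n$ is at most that of $m$, and $n\ge1$ on the image of $O$. By the coarea formula, some set $U=\{n>t\}$ with $0<t<1$ has perimeter at most $4\pi(k-1)+\eta$. After a change on a null set, $U$ lies in $W$ and contains the image of $O$.
\end{proof}

\subsection{Proof of Theorem \ref{profile}}

Put $A=4\pi(k-1)$ and suppose the theorem fails for $v$. If $M$ is closed let $D=M$. Otherwise let $D$ be a closed metric neighborhood of the convex core with $F(I^6)\subset\inte D$. Since $D$ is convex, intersecting a bounded set with $D$ does not increase its perimeter, and it does not change its $\mu$-measure. By compactness and lower semicontinuity for subsets of $D$, there is $\eta>0$ such that every bounded set $E$ satisfies
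\begin{equation}\label{gap}
\Per(E)\le A+2\eta,\quad\mu(E)\le v\quad\Longrightarrow\quad\mu(E)<v-\eta.
\end{equation}

Call $P\subset I^6$ \emph{enclosed} if a neighborhood of $F(P)$ lies in a bounded set $U$ with $\mu(U)\le v$ and $\Per(U)\le A+\eta$. We will show that $I^6$ is enclosed. This is a contradiction, because $\mu(F(I^6))=1$.

The $\delta$-neighborhood of a segment of bounded length in $D$ is covered by $O(1/\delta)$ balls of radius $2\delta$, whose union has perimeter $O(\delta)$ and volume $O(\delta^2)$. So $\{0\}$ is enclosed. For the same reason we can divide $I^6$ into finitely many small cubes $Q$ such that the images of the chords $\sigma_j(u)$, $u\in Q$, lie in an open set $T_Q$ with $\Per(T_Q)\le\eta$ and $\mu(T_Q)\le\eta$. Adding the cubes one at a time, it remains to prove the following.

\medskip\noindent{\bf Claim.} Suppose $P$ is compact, connected, contains $0$ and is enclosed. If the cube $Q$ meets $P$, then $P'=P\cup Q$ is enclosed.

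\smallskip
Let $U$ enclose $P$ and put $U_1=U\cup T_Q$. Then $\Per(U_1)\le A+2\eta$, and $\mu(U_1)\le v$ by \eqref{gap}. Cover $F(P')$ by finitely many small open balls $B_i$ with $\mu(B_i)<\eta$ and closures in $\inte(U_1\cap D)$. On $\bar B_i$ choose a smooth vector field $\xi_i$ with $|\xi_i|\le1$ which is the outward unit normal on $\partial B_i$. Choose a smooth function $h\ge0$, supported in $\inte(U_1\cap D)$, with $h>\operatorname{div}\xi_i$ on each $B_i$.

Let $W$ minimize
\[J(E)=\Per(E)+\int_{M\setminus E}h\]
among bounded sets with $\mu(E)\le v$. A minimizer exists, since we may restrict to subsets of $D$. We have $\Per(W)\le J(U_1)\le A+2\eta$, so $\mu(W)<v-\eta$ by \eqref{gap}. Thus the constraint does not restrict small perturbations of $W$. By the regularity theory for prescribed mean curvature in dimension three \cite{Mag,Mor}, we may take $W$ to be a domain, and its boundary has $\kappa_1+\kappa_2=h\ge0$.

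The set $W\cup B_i$ also satisfies the constraint. By the divergence theorem,
\[\Per(W\cup B_i)-\Per(W)\le\Per(B_i)-\Per(W\cap B_i)\le\int_{B_i\setminus W}\operatorname{div}\xi_i.\]
So $J(W\cup B_i)<J(W)$ unless $B_i\subset W$. Hence $F(P')\subset\inte W$.

Apply Proposition \ref{enclose} to the component of $W$ containing $F(P')$. It gives a set $U'\subset W$ which contains a neighborhood of $F(P')$ and has $\Per(U')\le A+\eta$. Since $\mu(U')\le\mu(W)\le v$, the set $P'$ is enclosed. \qed

\section{Isoperimetric surfaces}

We start from the following inequality, which extends to sets of finite perimeter by approximation.

\begin{thm}[{\cite[Theorem 3.3]{BCW}}]\label{disc}
If a subset of a ball of radius $r$ in $\HH^3$ has half its volume, then its boundary inside the open ball has area at least $2\pi(\cosh r-1)$.
\end{thm}

The translates of an embedded ball leave gaps between them, and a bisecting surface must cross these gaps too.

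\begin{pro}\label{gaps}
Suppose that $B$ is an embedded ball of radius $r$ in a complete hyperbolic 3-manifold $M$, and that a bounded set $E\subset M$ contains half the volume of $B$. Then
\[\Per(E)\ge\frac{2\pi^2}{3}\cosh r-4\pi.\]
\end{pro}

\begin{proof}
Write $C=\cosh r$ and $A=\Per(E)$, and suppose $A<\frac{2\pi^2}{3}C-4\pi$. By approximation we may assume $E$ is smooth. Theorem \ref{disc} gives $A\ge2\pi(C-1)$, so $C>21$. Also $A<6.6\,C$.

Let $p\in\HH^3$ be a lift of the center of $B$, and let $B_\rho$ be the open ball of radius $\rho$ about $p$. Let $V$ be the open Dirichlet domain at $p$, and let $\Sigma\subset\HH^3$ be the preimage of $\partial E$. Define $R<2r$ by $\sinh R=\frac{2}{\sqrt3}\sinh r$.

No point is at distance less than $R$ from three points of the orbit of $p$. For two of the three would subtend an angle at most $2\pi/3$, and so would be less than $2r$ apart. Thus $B_R\to M$ is at most two-to-one, and
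\[\area(\Sigma\cap V)\le A,\qquad\area(\Sigma\cap B_R)\le2A.\]

Let $E_\rho\subset S^2$ be the set of unit vectors $\xi$ at $p$ for which $\exp(\rho\xi)$ lies over $E$, and let $|E_\rho|$ be its area.

\claim{1} For $r\le\rho<R$ we have $\big||E_\rho|-2\pi\big|\le2A/\sinh^2r$.

\smallskip
For $t<\rho$, radial projection bounds $\big||E_\rho|-|E_t|\big|$ by the integral of $\sinh^{-2}s$ over $\Sigma\cap(B_\rho\setminus B_t)$, where $s$ is the distance to $p$. Average over $t\in[0,r]$ with density proportional to $\sinh^2t$. The average of $|E_t|$ is $2\pi$. The integrand becomes $\vol(B_{\min(s,r)})/(\vol(B_r)\sinh^2s)$. This is at most $1/\sinh^2r$, because $\vol(B_s)/\sinh^2s$ is increasing. This proves Claim 1.

\medskip
Let $L(\rho)$ be the length of $\partial E_\rho$. Let $L^*(\rho)$ be the length of the part on which $\exp(\rho\xi)\in V$. Put $z=\sinh r/\sinh\rho$ and $\theta=2\sqrt{1-z^2}$.

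\claim{2} For almost every $\rho\in(r,R)$,
\[L^*(\rho)\ge(1-\theta)\Big(2\pi-\frac{2A}{\sinh^2r}\Big)-\frac{L(\rho)}{3C}.\]

An orbit point $q$ with $d(p,q)=2d$ and $r\le d\le\rho$ determines a cap
\[H_q(\rho)=\{\xi:d(\exp(\rho\xi),q)\le\rho\}.\]
Outside these caps $\exp(\rho\xi)\in V$. The angular radius $\beta_q(\rho)$ of the cap satisfies
\[\sin^2\beta_q(\rho)=\frac{1-\sinh^2d/\sinh^2\rho}{\cosh^2d}.\]
The ratio $\sin\beta_q(\rho)/\sin\beta_q(R)$ decreases with $d$, and equals $\theta$ when $d=r$. Since $x/\sin x$ is increasing, $\beta_q(\rho)\le\theta\beta_q(R)$. Also $\sin\beta_q(R)\le1/(2C)$. The larger caps $H_q(R)$ have disjoint interiors, by the observation about three orbit points.

Collapse each $H_q(\rho)$ to its center, stretch the rest of $H_q(R)$ linearly along radii, and leave the remainder of $S^2$ fixed. This map is $(1-\theta)^{-1}$-Lipschitz. So the image $E'$ of $E_\rho$ has perimeter at most $L^*(\rho)/(1-\theta)$.

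Up to a null set, the symmetric difference of $E'$ and $E_\rho$ is covered by the radial arcs joining $\partial E_\rho\cap H_q(R)$ to the center of $H_q(R)$. Its area is therefore at most
\[L(\rho)\max_q\tan(\beta_q(R)/2)\le L(\rho)/(3C).\]
The isoperimetric inequality on $S^2$ shows that $E'$ has perimeter at least $2\pi-\big||E'|-2\pi\big|$. Claim 2 now follows from Claim 1.

\medskip
We have $\sinh\rho\,d\rho\ge\tanh r\,d(\sinh\rho)$, so
\[\int_r^R(1-\theta)\sinh\rho\,d\rho\ge\frac{\sinh^2r}{C}\int_{\sqrt3/2}^1\frac{1-2\sqrt{1-z^2}}{z^2}\,dz=\frac{\sinh^2r}{C}\Big(\frac\pi3-1\Big).\]
By the coarea formula $\int_r^RL\sinh\rho\,d\rho\le2A$, and $\int_r^RL^*\sinh\rho\,d\rho$ is at most the area of $\Sigma\cap V$ outside $B_r$. Apply Theorem \ref{disc} inside $B_r$ and Claim 2 outside it, noting that $2A/\sinh^2r<2\pi$. We obtain
\begin{align*}
A&\ge2\pi(C-1)+\Big(\frac\pi3-1\Big)\frac{2\pi\sinh^2r-2A}{C}-\frac{2A}{3C}\\
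&=\frac{2\pi^2}{3}C-2\pi-\Big(\frac\pi3-1\Big)\frac{2\pi+2A}{C}-\frac{2A}{3C}.
\end{align*}
The last two terms together subtract less than $0.7+4.4<2\pi$. This contradicts our assumption on $A$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{hyp}}

It suffices to prove the inequalities for every radius less than $r$. So we may assume that the closed ball $B$ is embedded and lies in the interior of the convex core.

\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{BCW}, the exponential maps at the centers give a 1-Lipschitz diffeomorphism $f$ from $B$ to a ball of radius $r$ in $\HH^3$. Let $\mu$ be the pullback under $f$ of normalized hyperbolic volume. Theorem \ref{profile} gives a set $E$ with $\mu(E)=\frac12$ and $\Per(E)\le4\pi(k-1)$. The set $f(E\cap B)$ has half the volume of the hyperbolic ball, and $f$ does not increase area. By Theorem \ref{disc},
\[2\pi(\cosh r-1)\le4\pi(k-1).\qedhere\]
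\end{proof}

Say that discrete torsion-free groups $\Gamma_i$ \emph{converge strongly} to a Kleinian group $\Gamma$ if they converge geometrically and there are surjections $\Gamma\to\Gamma_i$ which converge pointwise to the inclusion.

\begin{lem}\label{persist}
Suppose that $\Gamma_i$ converges strongly to $\Gamma$, and that the convex core of $\HH^3/\Gamma$ contains an embedded ball of radius $r$. If $r'<r$, then for large $i$ the convex core of $\HH^3/\Gamma_i$ contains an embedded ball of radius $r'$.
\end{lem}

\begin{proof}
Lift the concentric closed ball of radius $r'$ to $\HH^3$. It embeds in $\HH^3/\Gamma_i$ for large $i$, by geometric convergence. It lies in the interior of the convex hull of finitely many fixed points of loxodromic elements of $\Gamma$, and these points are limits of fixed points of loxodromic elements of $\Gamma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
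First suppose that $M$ is closed or convex cocompact. Apply Theorem \ref{profile} to normalized volume on $B$, with $v=\frac12$. Theorem \ref{disc} and Proposition \ref{gaps} give the two inequalities.

In general, $\pi_1M$ is a strong limit of geometrically finite groups whose cusps all have rank two. This is the strong form of the density theorem of Namazi--Souto \cite{NS2} and Ohshika \cite{Oh}; see also \cite{FPS}. By hyperbolic Dehn filling \cite{Com,Brom}, each of these groups is a strong limit of cocompact or convex cocompact groups. All the groups involved are generated by $k$ elements, so two applications of Lemma \ref{persist} complete the proof.
\end{proof}

\section{Examples}

We now prove Theorem \ref{sharp}. Given a large $r$, let $g$ be the least integer with $g\ge\frac\pi6\cosh r+1$, and put $n=2g-1$. Define $r_0$ by $\cosh^2r_0=(3n/\pi)^2-1$. Since $3n/\pi\ge\cosh r+3/\pi$, we have $r_0>r$. We will find a fibered manifold with fiber of genus $g$ whose infinite cyclic cover contains a ball of radius $r_0$, and then close up that cover with handlebodies.

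Let $T=\mathbb R^2/\mathbb Z^2$. The map $\omega(x,y)=(x-y,x)$ has order six and permutes the circles $y=\frac12$, $x-y=\frac12$ and $x=\frac12$. Orient these in the directions $(1,0)$, $(1,1)$ and $(0,1)$. In $T\times\mathbb R/\mathbb Z$, with last coordinate $z$, lift the first circle to the curve $z=\epsilon\cos2\pi x$. Its images under $\omega\times\mathrm{id}$ form a three-component link $L$, whose type does not depend on the small number $\epsilon>0$. Let $\alpha$ be the vertical circle over $0\in T$.

\claim{1} The complement of $L\cup\alpha$ is hyperbolic.

\smallskip
The function $x+y+z$ increases along all four components. So the complement fibers over the circle, with fiber a punctured torus and monodromy acting trivially on the homology of the closed torus. The classes of the four components in $H_1(T\times S^1)$ are primitive, pairwise non-parallel, and span.

If the monodromy were periodic it would be conjugate to a translation, and the four classes would be parallel. A reducing curve which is essential in the closed torus would sweep out a nonseparating torus missing the link, which is impossible since the classes span. A reducing curve bounding a disc with at least two punctures would give a solid torus in which the link has winding number at least two. But a solid torus can contain only one of the components, with winding number one. So the monodromy is pseudo-Anosov, and Claim 1 follows from \cite{Th}.

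\medskip
Put $\alpha$ back as a cone locus of order $n$. By hyperbolic Dehn filling, for large $n$ the resulting orbifold is $\HH^3/G$ for a lattice $G$, and $\alpha$ is geodesic.

\claim{2} Distinct lifts of $\alpha$ to $\HH^3$ are at least $2r_0$ apart.

\smallskip
This is a collar estimate of the type in \cite{GM}. Lift $\omega\times\mathrm{id}$ to a map fixing a lift $\tilde\alpha$ pointwise, whose sixth power is the meridian of order $n$. By Mostow--Prasad rigidity it induces an isometry $f$ normalizing $G$. We have $f^i\in G$ only when $6$ divides $i$, because $\omega$ has order six on homology. So $f$ has order $6n$ and $\langle G,f\rangle$ is discrete. Since $f$ commutes with the translations and rotations of $G$ along $\tilde\alpha$, it is a rotation about $\tilde\alpha$. Passing to a power, we may assume its angle is $2\pi/6n$.

If $\gamma\in G$ does not preserve $\tilde\alpha$, then $\langle f,\gamma\rangle$ is non-elementary, since $6n\ge7$. Let $\delta$ be the complex distance from $\tilde\alpha$ to $\gamma\tilde\alpha$. J\o rgensen's inequality $|\operatorname{tr}^2f-4|+|\operatorname{tr}[f,\gamma]-2|\ge1$ reads
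\[4\sin^2(\pi/6n)\big(1+|\sinh^2(\delta/2)|\big)\ge1.\]
Hence $\cosh^2(\operatorname{Re}\delta/2)\ge|\sinh^2(\delta/2)|\ge(3n/\pi)^2-1$. This proves Claim 2.

\claim{3} The orbifold has a finite manifold cover which fibers over the circle, whose fiber $S$ has genus $g$ and six punctures. The infinite cyclic cover $\HH^3/\pi_1S$ contains an embedded ball of radius $r_0$.

\smallskip
Label $n$ unit squares by $\mathbb Z/n$, and let $\tau=(0\;1)(2\;3)\cdots(n-3\;\,n-2)$. Glue the right side of square $i$ to the left side of square $i+1$, and its top to the bottom of square $\tau(i)+2$. The commutator of the two gluing permutations is conjugate to the product of $\tau$ and $(1\;2)(3\;4)\cdots(n-2\;\,n-1)$, which is an $n$-cycle. So the resulting surface $Y$ has one vertex and genus $g$, and $Y\to T$ is totally branched over $0$. Let $\hat L\subset Y\times S^1$ be the preimage of $L$. Then $N=(Y\times S^1)\setminus\hat L$ is a manifold covering the orbifold.

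Crossing a side $e$ rightward or upward increases the label by a number $c_e\in\{1,2,3\}$, and $\sum c_e=3n$. Away from the vertex, let $\nu_e$ be a closed 1-form dual to $e$, supported near $e$ and nonnegative along the lifts of the three oriented circles. The form
\[\frac1n\Big(dx+dy+\sum_e(c_e-1)\nu_e\Big)\]
has integer periods, and its period around the single vertex is zero. After a change near the vertex it is the differential of a map $b:Y\to\mathbb R/\mathbb Z$.

The map $b$ is strictly increasing along the lifted circles. They cross each side twice, so its total degree on them is $\frac2n\sum c_e=6$. For small $\epsilon$, therefore, $z+b$ fibers $N$ over the circle, and the fiber $S$ is a copy of $Y$ with six punctures.

The preimage of $\alpha$ in $N$ has degree one over the circle. So no nontrivial element of $\pi_1S$ preserves $\tilde\alpha$. By Claim 2, a ball of radius $r_0$ centered on $\tilde\alpha$ embeds in $\HH^3/\pi_1S$. This proves Claim 3.

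\medskip
The last step follows Brock--Dunfield \cite{BD}; see also Namazi--Souto \cite{NS1}. Let $\phi$ be a power of the monodromy which fixes each puncture. Truncate $S$ and attach a six-holed sphere, to get a closed surface $\bar S$ of genus $g+5$. Extend $\phi$ by the identity, and choose a pants decomposition $\mathcal P$ of $\bar S$ containing $\partial S$.

Identify $\bar S$ with the boundary of a handlebody so that $\mathcal P$ is far, in the curve complex, from the curves bounding discs \cite{He}. Then no essential disc, annulus or M\"obius band misses $\mathcal P$. By hyperbolization \cite{Kap}, the handlebody with $\mathcal P$ removed has a finite volume hyperbolic structure whose boundary consists of totally geodesic thrice-punctured spheres. For large $j$ the same is true of the manifold $Q_j$ obtained from $S\times I$ by removing the curves of $\phi^{-j}\mathcal P$ from the bottom and those of $\phi^j\mathcal P$ from the top.

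Each $Q_j$ is the convex core of a Kleinian surface group in which the removed curves have length zero. These curves converge projectively to the two invariant laminations of $\phi$. By the double limit theorem \cite{Th}, a subsequence of the groups converges algebraically. By continuity of length \cite{Br}, the limit is doubly degenerate with those ending laminations, and so the convergence is strong \cite{Th}. By the ending lamination theorem \cite{BCM}, the limit is $\HH^3/\pi_1S$. Lemma \ref{persist} now shows that some $Q_j$ contains an embedded ball of radius greater than $r$.

Glue two copies of the handlebody, marked by $\phi^{\pm j}$, to the two sides of $Q_j$, and glue them to each other along the six-holed sphere. Thrice-punctured spheres are rigid, so the result is a finite volume hyperbolic manifold containing $Q_j$. It is the complement of a link in a closed manifold with a Heegaard splitting of genus $g+5$, and each component of the link lies on a parallel copy of the Heegaard surface.

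Performing $1/q$ surgery on each component, with the surface framing, only changes the gluing map of the splitting by Dehn twists. For large $q$ the resulting closed manifold is hyperbolic and, by Lemma \ref{persist}, contains an embedded ball of radius $r$. Its Heegaard genus is at most $g+5<\frac\pi6\cosh r+7$. \qed

\end{document}
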